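\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\K}{\mathcal{K}}
\newcommand{\id}{\operatorname{id}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Sharp gap theorems for Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the shrinkers $\mathbb{S}^k\times\mathbb{R}^{n-k}$ and their quotients, among all complete Ricci shrinkers, by one upper curvature bound whose constant is optimal and independent of the dimension. This is a Ricci flow counterpart of the Cao-Li gap theorem for self-shrinkers. In particular, a shrinker with sectional curvature at most $\frac{1}{2(n-2)}$ is covered by $\mathbb{R}^n$, $\mathbb{S}^n$, or $\mathbb{S}^{n-1}\times\mathbb{R}$. We also prove local versions with constants independent of the entropy. As an application, we determine the two smallest rates at which the sectional curvature can blow up near a singular point of a Ricci flow, with no Type~I assumption.
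\end{abstract}

\section{Introduction}

Throughout this article, manifolds are connected and $n\ge 3$. By a Ricci shrinker $(M^n,g,f,p)$ we mean a complete Riemannian manifold carrying a function $f$ with
\begin{align}\label{eq:shrinker}
    \Ric+\nabla^2 f=\frac12 g,\qquad |\nabla f|^2+R=f,
\end{align}
together with a minimum point $p$ of $f$. The basic examples are the gaussian shrinker $\mathbb{R}^n$ and the products $\mathbb{S}^k\times\mathbb{R}^{n-k}$, $2\le k\le n$, where $\mathbb{S}^k$ has constant curvature $\frac{1}{2(k-1)}$. We call a shrinker \emph{standard} if it is gaussian or a finite quotient of one of these products.

Many gap theorems separate the gaussian shrinker from all the others. They are stated in terms of the entropy \cite{CN09,Yo12}, the Gromov-Hausdorff distance \cite{LW20,LLW21}, or the curvature \cite{MW11,Zh18,CMZ25}. For example, Munteanu-Wang \cite{MW11} showed that $|{\Ric}|\le\frac{1}{100n}$ forces flatness, and Chan-Zhang recently obtained a local version.

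\begin{Theorem}[{\cite[Theorem 1.2]{CZ26}}]\label{Thm:CZ}
There is an $\varepsilon(n)>0$ such that every Ricci shrinker $(M^n,g,f,p)$ with $\Ric\le\varepsilon(n) g$ on $B(p,1)$ is gaussian.
\end{Theorem}

These results do not say where the gap ends, or which shrinkers appear there. For the mean curvature flow both questions have a complete answer. Extending work of Le-Sesum \cite{LS11}, Cao-Li \cite{CL13} proved that a complete self-shrinker of polynomial volume growth with $|A|^2\le\frac12$ is a plane, a round sphere, or a round cylinder. We prove a theorem of this kind for Ricci shrinkers.

Write $K(u,v)$ for the sectional curvature and $K_{\max}(x)$ for its maximum at $x$. Define
\begin{align}\label{eq:def}
    \K(x):=\max\ \sum_{j=3}^n\max\big\{K(e_1,e_j),\,K(e_2,e_j)\big\},
\end{align}
where the outer maximum is over all orthonormal bases of $T_xM$. Thus $\K$ is a sum of sectional curvatures like the Ricci curvature, except that each term may use either of two directions. Clearly
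\begin{align}\label{eq:K and sec}
    \K\le (n-2)K_{\max}.
\end{align}

\begin{Theorem}\label{Thm:sharp}
A Ricci shrinker $(M^n,g,f,p)$ satisfies
\begin{align*}
    \K\le\frac12\quad\text{ on }\quad M
\end{align*}
if and only if it is standard. One has $\K\equiv0$ on $\mathbb{R}^n$, $\K\equiv\frac{n-2}{2(n-1)}$ on $\mathbb{S}^n$, and $\K\equiv\frac12$ on $\mathbb{S}^k\times\mathbb{R}^{n-k}$ for every $2\le k\le n-1$.
\end{Theorem}

By \eqref{eq:K and sec}, this determines the first two gaps for the sectional curvature.

\begin{Corollary}\label{Cor:sec}
A Ricci shrinker with $K_{\max}\le\frac{1}{2(n-2)}$ is gaussian, or a finite quotient of $\mathbb{S}^n$ or $\mathbb{S}^{n-1}\times\mathbb{R}$. In particular, a nonflat shrinker has $\sup_MK_{\max}\ge\frac{1}{2(n-1)}$, with equality only for the quotients of $\mathbb{S}^n$.
\end{Corollary}

\noindent\emph{Remarks.}
\begin{enumerate}[(1)]
    \item No lower bound on the curvature, the volume, or the entropy is assumed. The closest results we know of require more. Catino \cite{Ca13} assumed $\Ric\ge0$ and a pinching of the Weyl tensor. Wu-Wu \cite{WW25} treated the bound $K_{\max}\le\frac14$ for noncompact four-dimensional shrinkers with $\Ric\ge0$. For Einstein manifolds with an upper sectional curvature bound, see Xu-Gu \cite{XG14}.
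    \item No larger constant than $\frac12$ works in all dimensions, since $\K\equiv\frac12+\frac1{n+2}$ on $\mathbb{CP}^{n/2}$.
    \item We do not determine the optimal constants in the gaps for the Ricci curvature alone or for the entropy. To our knowledge these remain open; see \cite{BW26} for a related conjecture on the entropy.
\end{enumerate}

Theorem \ref{Thm:sharp} can be localized, and in each dimension it persists slightly beyond $\frac12$. As in Theorem \ref{Thm:CZ}, the constants do not depend on the entropy, so the shrinker may be arbitrarily collapsed.

\begin{Theorem}\label{Thm:local}
Let $(M^n,g,f,p)$ be a Ricci shrinker.
\begin{enumerate}[(1)]
    \item For each $c<\frac12$ there is an $r=r(n,c)$ such that, if $\K\le c$ on $B(p,r)$, then $M$ is gaussian or a quotient of $\mathbb{S}^n$.
    \item For each $\Lambda$ there is an $\varepsilon=\varepsilon(n,\Lambda)>0$ such that, if $f$ has no critical value above $\Lambda$ (for instance, if $R\le\Lambda$) and $\K\le\frac12+\varepsilon$ on $B(p,\varepsilon^{-1})$, then $M$ is standard.
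    \item There is an $\varepsilon_0=\varepsilon_0(n)>0$ such that, if $\K\le\frac12+\varepsilon_0$ on $M$, then $M$ is standard.
\end{enumerate}
\end{Theorem}

Finally, consider a Ricci flow $(M^n,g_t)_{t\in[-T,0)}$ on a closed manifold. Following \cite{EMT11}, a point is \emph{singular} if the curvature is unbounded on each of its neighborhoods as $t\to0$. For a function $Q$ on space-time, define its blow-up rate at $x$ by
\begin{align*}
    \rho_x(Q):=\sup_{A>0}\ \limsup_{t\to0}\ \Big(|t|\sup_{B_{g_t}(x,A\sqrt{|t|})}Q(\cdot,t)\Big).
\end{align*}

\begin{Theorem}[Sharp conditions for removable and cylindrical singularities]\label{Thm:flow}
Let $(M^n,g_t)_{t\in[-T,0)}$ be a Ricci flow on a closed manifold, and let $x\in M$.
\begin{enumerate}[(1)]
    \item If $\rho_x(\K)<\frac{n-2}{2(n-1)}$, in particular if $\rho_x(K_{\max})<\frac{1}{2(n-1)}$, then $x$ is not singular.
    \item If $\rho_x(\K)<\frac12$, in particular if $\rho_x(K_{\max})<\frac1{2(n-2)}$, then either $x$ is not singular, or $M$ shrinks to a round point at $t=0$.
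    \item If $\limsup_{t\to0}|t|\max_M\K\le\frac12+\varepsilon_0(n)$, then the flow is of Type I, and every fixed-point blow-up limit at a singular point is a finite quotient of some $\mathbb{S}^k\times\mathbb{R}^{n-k}$, $2\le k\le n$.
\end{enumerate}
\end{Theorem}

\noindent\emph{Remarks.}
\begin{enumerate}[(1)]
    \item The flows on $\mathbb{S}^n$ and $\mathbb{S}^{n-1}\times\mathbb{S}^1$ show that all four constants in (1) and (2) are optimal. Lower bounds for blow-up rates with small or inexplicit constants were obtained in \cite{EMT11,Wa12,BD22,CZ26}.
    \item The proof also gives a sharp gap for ancient solutions, with no noncollapsing assumption; see Theorem \ref{Thm:ancient}.
\end{enumerate}

All these results rest on one observation. Let $\omega$ be the largest eigenvalue of the Ricci tensor minus the smallest one. Because of an exact cancellation in the reaction term, along any Ricci flow
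\begin{align*}
    (\partial_t-\Delta)\,\omega\le2\K\omega,
\end{align*}
with equality on every round cylinder. In dimensions three and four, $\omega$ is, up to a factor, one of the quantities in Hamilton's pinching estimates \cite{Ha86}.

\section{Preliminaries}

We collect here the algebraic properties of $\K$ and the known facts about shrinkers that will be used.

\subsection{The quantity $\K$}

Our convention is $K(u,v)=\Rm(u,v,u,v)$ for orthonormal $u,v$. Given such a pair, let $J_u$ and $J_v$ be the restrictions of $\Rm(u,\cdot,u,\cdot)$ and $\Rm(v,\cdot,v,\cdot)$ to $\{u,v\}^\perp$. For a symmetric form $D$, let $\|D\|_1$ be the sum of the absolute values of its eigenvalues. This is also the maximum of $\sum_j|D_{jj}|$ over orthonormal bases. Since $2\max\{a,b\}=a+b+|a-b|$, we obtain
\begin{align}\label{eq:trace norm}
    \K=\max_{u,v}\Big(\tfrac12\Ric(u,u)+\tfrac12\Ric(v,v)-K(u,v)+\tfrac12\|J_u-J_v\|_1\Big).
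\end{align}

\begin{Lemma}\label{Lm:bound}
Every algebraic curvature tensor in dimension $n\ge3$ satisfies
\begin{align*}
    |{\Rm}|\le C(n)\big(\max\{\K,0\}+\max\{-R,0\}\big).
\end{align*}
\end{Lemma}

\begin{proof}
By homogeneity and continuity, it suffices to show that $\K\le0$ and $R\ge0$ imply $\Rm=0$. In any orthonormal basis, $\Ric(e_i,e_i)-K(e_i,e_j)\le\K\le0$ for $i\ne j$. The left-hand sides add up to $(n-2)R\ge0$, so they all vanish. Summing over $j$ gives $(n-2)\Ric(e_i,e_i)=0$. Hence all sectional curvatures vanish.
\end{proof}

\begin{Lemma}\label{Lm:examples}
On the standard shrinkers, $\K$ has the values listed in Theorem \ref{Thm:sharp}. On $\mathbb{CP}^{n/2}$ with $\Ric=\frac12g$, we have $\K=\frac12+\frac1{n+2}$.
\end{Lemma}

\begin{proof}
The cases of $\mathbb{R}^n$ and $\mathbb{S}^n$ are immediate. On $\mathbb{S}^k\times\mathbb{R}^{n-k}$ with $2\le k\le n-1$, let $\Pi$ be the projection onto $T\mathbb{S}^k$. Then $K(e_i,e_j)=(\Pi_{ii}\Pi_{jj}-\Pi_{ij}^2)/(2k-2)$. With $a=\max\{\Pi_{11},\Pi_{22}\}\le1$, the sum in \eqref{eq:def} is at most $a(k-a)/(2k-2)\le\frac12$. Equality holds in a basis adapted to the product with $e_1\in T\mathbb{S}^k$ and $e_2\in T\mathbb{R}^{n-k}$.

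On $\mathbb{CP}^{n/2}$ with holomorphic sectional curvature $4$, let $a$ be the value of the K\"ahler form on $(u,v)$. Then $\Ric=(n+2)g$, $K(u,v)=1+3a^2$, and the eigenvalues of $J_u-J_v$ are $\pm3(1-a^2)$ and zeros. So \eqref{eq:trace norm} gives $\K=n+4$, and it remains to rescale.
\end{proof}

\subsection{Identities and estimates on shrinkers}

Put $\Delta_f=\Delta-\nabla_{\nabla f}$ and $\Rm(h)_{ij}=R_{ikjl}h_{kl}$. Every solution of \eqref{eq:shrinker}, complete or not, satisfies
\begin{align}\label{eq:identities}
    \nabla R=2\Ric(\nabla f),\qquad \Delta_fR=R-2|{\Ric}|^2,\qquad \Delta_f\Ric=\Ric-2\Rm(\Ric).
\end{align}
On a complete shrinker, $R\ge0$ by \cite{Che09}, and $R$ vanishes somewhere only if the shrinker is gaussian \cite{PRS11}. By \cite{CZ10} and \cite[Lemma 2.1]{HM11},
\begin{align}\label{eq:potential}
    \tfrac14\big(d(p,\cdot)-5n\big)_+^2\le f\le\tfrac14\big(d(p,\cdot)+\sqrt{2n}\big)^2.
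\end{align}
Thus $f$ is proper. The same holds on the universal cover, so $\pi_1(M)$ is finite.

Let $m$ be the probability measure proportional to $e^{-f}dg$. Integrating $\Delta_ff=\frac n2-f$ gives $\int f\,dm=\frac n2$. Hence
\begin{align}\label{eq:tail}
    \int|\nabla f|^2\,dm\le\frac n2,\qquad m\big(M\setminus B(p,r)\big)\le\frac{2n}{(r-5n)^2}\quad\text{ for } r>5n.
\end{align}
We also have the Bakry-\'Emery inequality \cite{BE85}: if $u$ is Lipschitz with compact support and has mean $\bar u$, then
\begin{align}\label{eq:Poincare}
    \int(u-\bar u)^2\,dm\le2\int|\nabla u|^2\,dm.
\end{align}
Lastly, for every compactly supported Lipschitz function $\eta$, \eqref{eq:identities} gives
\begin{align}\label{eq:scalar integral}
    \int\eta\,\big(R-2|{\Ric}|^2\big)\,dm=-2\int\Ric(\nabla\eta,\nabla f)\,dm.
\end{align}

\subsection{Rigidity of cylinders}

The following theorem of Colding-Minicozzi is needed only for Theorem \ref{Thm:local} (2), (3) and their consequence, Theorem \ref{Thm:flow} (3). The case $k=n-1$ was proved independently by Li-Wang \cite{LW24}.

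\begin{Theorem}[\cite{CM25}]\label{Thm:CM}
Let $2\le k\le n-1$. Suppose that Ricci shrinkers $(M_i,g_i,f_i,p_i)$ converge, together with their potentials, to $\mathbb{S}^k\times\mathbb{R}^{n-k}$ in the smooth pointed Cheeger-Gromov sense. Then $M_i$ is isometric to $\mathbb{S}^k\times\mathbb{R}^{n-k}$ for all large $i$.
\end{Theorem}

\section{The proof of Theorem \ref{Thm:sharp}}

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\Ric$, and let $\omega=\lambda_n-\lambda_1$. We begin with the inequality announced in the introduction.

\begin{Lemma}\label{Lm:key}
In any corresponding orthonormal eigenbasis $e_1,\dots,e_n$,
\begin{align}\label{eq:key}
    \Rm(\Ric)(e_n,e_n)-\Rm(\Ric)(e_1,e_1)\le\K\omega.
\end{align}
Consequently, $(\partial_t-\Delta)\omega\le2\K\omega$ in the barrier sense along any Ricci flow. On a shrinker, every compactly supported Lipschitz function $\eta$ satisfies
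\begin{align}\label{eq:Caccioppoli}
    \int|\nabla(\eta\omega)|^2\,dm\le\int\big((2\K-1)\eta^2+|\nabla\eta|^2\big)\,\omega^2\,dm.
\end{align}
\end{Lemma}

\begin{proof}
Write $K_{ij}=R_{ijij}$, so that $K_{ii}=0$ and $\sum_jK_{ij}=\lambda_i$. The left-hand side of \eqref{eq:key} is $\sum_j(K_{nj}-K_{1j})\lambda_j$. We add to it
\begin{align*}
    0=\lambda_n\sum_jK_{1j}-\lambda_1\sum_jK_{nj},
\end{align*}
and obtain
\begin{align*}
    \sum_j\Big(K_{nj}(\lambda_j-\lambda_1)+K_{1j}(\lambda_n-\lambda_j)\Big).
\end{align*}
The terms with $j=1$ and $j=n$ vanish. In every other term, the two coefficients are nonnegative and add up to $\omega$. So the sum is at most $\omega\sum_{1<j<n}\max\{K_{1j},K_{nj}\}\le\K\omega$.

Extend $e_1$ and $e_n$ from a given point by radial parallel transport. Then $\Ric(e_n,e_n)-\Ric(e_1,e_1)$ is a smooth lower barrier for $\omega$ at that point. Along a Ricci flow we do the same in Uhlenbeck's gauge, where $(\partial_t-\Delta)\Ric=2\Rm(\Ric)$, and the parabolic inequality follows. On a shrinker, \eqref{eq:identities} and \eqref{eq:key} give
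\begin{align*}
    \Delta_f\omega\ge(1-2\K)\omega
\end{align*}
in the barrier sense. The barriers have locally uniform $C^2$ bounds, so $\omega$ is semiconvex and the inequality holds in distributions. Testing with $\eta^2\omega$ gives \eqref{eq:Caccioppoli}.
\end{proof}

Next we treat the equality case. The following two lemmas are stated locally, because in Section \ref{sec:local} they will be applied to incomplete limits.

\begin{Lemma}\label{Lm:equality}
Let $(U^n,g,f)$ be a possibly incomplete solution of \eqref{eq:shrinker} on which $\K\le\frac12$ and $\omega$ is constant.
\begin{enumerate}[(1)]
    \item We have $0\le\Ric\le\frac12g$. In particular, $R-2|{\Ric}|^2\ge0$.
    \item If moreover $R\equiv2|{\Ric}|^2$, then $U$ is locally a product $U_+^k\times U_0^{n-k}$ with $k\neq1$, where $\Ric=\frac12g$ on $U_+$ and $\Ric=0$ on $U_0$, and $f$ is a function on $U_0$. If $k\ge2$, then $U_0$ is flat. If $k\ge3$, then $U_+$ itself satisfies $\K\le\frac12$.
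\end{enumerate}
\end{Lemma}

\begin{proof}
(1) If $\omega=0$, then $\Ric=\lambda g$ with $\lambda$ constant by Schur's lemma, and \eqref{eq:identities} gives $\lambda\in\{0,\frac12\}$.

Suppose $\omega>0$. We work on the dense open set where the multiplicities of $\lambda_1$ and $\lambda_n$ are locally constant. There both eigenvalues are smooth. Let $\lambda$ be either of them, and let $e$ be a smooth unit eigenvector field. Differentiating $\Ric(e)=\lambda e$ twice yields
\begin{align*}
    \Delta_f\lambda=(\Delta_f\Ric)(e,e)+2\sum_a(\lambda g-\Ric)(\nabla_ae,\nabla_ae).
\end{align*}
Thus, by \eqref{eq:identities} and \eqref{eq:key}, any such fields $e_1$ and $e_n$ satisfy
\begin{align*}
    0=\Delta_f\omega\ge(1-2\K)\omega&+2\sum_a(\lambda_ng-\Ric)(\nabla_ae_n,\nabla_ae_n)\\
    &+2\sum_a(\Ric-\lambda_1g)(\nabla_ae_1,\nabla_ae_1).
\end{align*}
All three terms are nonnegative, so they vanish. This means that the eigendistributions of $\lambda_1$ and $\lambda_n$ are parallel, and therefore tangent to two distinct factors of a local product decomposition.

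Now $\lambda_1$ is a function on one of these factors, $\lambda_n$ is a function on the other, and their difference is constant. So both are locally constant. Restricting the last identity of \eqref{eq:identities} to either factor gives $\lambda=2\lambda^2$. Hence $\lambda_1=0$ and $\lambda_n=\frac12$ on a dense set, and thus everywhere.

(2) By (1), the equation $\sum_j\lambda_j(1-2\lambda_j)=0$ forces every eigenvalue to be $0$ or $\frac12$. The multiplicities are then constant, and the two eigendistributions are parallel by the argument above. This gives the splitting. We have $k\ne1$ because a curve is flat, and $f$ is constant along $U_+$ because $2\Ric(\nabla f)=\nabla R=0$.

Suppose $2\le k\le n-1$. Take a basis adapted to the product, with $e_1\in TU_+$ and $e_2\in TU_0$. Then
\begin{align*}
    \frac12\ge\K\ge\Ric(e_1,e_1)+\sum_{j\ge3,\ e_j\in TU_0}\max\{0,K(e_2,e_j)\}.
\end{align*}
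So $U_0$ has nonpositive sectional curvature. Being Ricci-flat, it is flat. The last assertion follows by using adapted bases with $e_1,e_2\in TU_+$.
\end{proof}

It remains to identify the Einstein factor. We argue at a plane of least curvature, a method that goes back to Berger; compare \cite{Br10}.

\begin{Lemma}\label{Lm:Einstein}
Let $(U^k,g)$, $k\ge3$, be a possibly incomplete manifold with $\Ric=\frac12g$ and $\K\le\frac12$. If the sectional curvature attains its infimum over $U$, then it is identically $\frac1{2(k-1)}$.
\end{Lemma}

\begin{proof}
Let the minimum $\sigma$ be attained on the plane spanned by orthonormal vectors $e_1,e_2$. On its orthogonal complement, define the symmetric forms
\begin{align*}
    B=\tfrac12(J_{e_1}+J_{e_2}),\qquad D=\tfrac12(J_{e_1}-J_{e_2}),\qquad S_{ab}=\tfrac12(R_{1a2b}+R_{1b2a}),\qquad B'=B-\sigma g.
\end{align*}
Note that $\tr B=\frac12-\sigma$. On an Einstein manifold with $\Ric=\frac12g$ we have (see \cite{Br10})
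\begin{align*}
    R_{1212}=(\Delta\Rm)_{1212}+\sum_{a,b}R_{12ab}^2+2\sum_{a,b}\big(R_{1a1b}R_{2a2b}-R_{1a2b}R_{2a1b}\big).
\end{align*}
The first term on the right is nonnegative by minimality, and the second is at least $2\sigma^2$. In the last sum only $a,b\ge3$ contribute, and
\begin{align*}
    \sum R_{1a1b}R_{2a2b}=|B|^2-|D|^2,\qquad \sum R_{1a2b}R_{2a1b}=\sum R_{1a2b}R_{1b2a}\le|S|^2.
\end{align*}
Therefore $\sigma\tr B\ge|B|^2-|D|^2-|S|^2$, which is the same as
\begin{align}\label{eq:Einstein}
    |B'|^2+\sigma\tr B'\le|D|^2+|S|^2.
\end{align}

We estimate $D$ in two ways. By \eqref{eq:trace norm}, the hypothesis $\K\le\frac12$ gives $\|D\|_1\le\sigma$. By the minimality of $\sigma$, we have $B'\pm D\ge0$, and evaluating in an eigenbasis of $D$ gives $\|D\|_1\le\tr B'$. Moreover, $D$ is trace-free since $g$ is Einstein, so its eigenvalues have absolute value at most $\frac12\|D\|_1$. Thus
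\begin{align*}
    |D|^2\le\tfrac12\|D\|_1^2\le\tfrac12\sigma\tr B'.
\end{align*}
Replacing $e_1,e_2$ by $(e_1\pm e_2)/\sqrt2$ leaves $B$ unchanged and turns $D$ into $S$. So $|S|^2$ obeys the same bound.

Now \eqref{eq:Einstein} forces $B'=0$. Taking the trace gives $\sigma=\frac1{2(k-1)}$. This is the average sectional curvature at every point, so the curvature is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:sharp}]
One implication is Lemma \ref{Lm:examples}. For the other, assume $\K\le\frac12$. We may pass to the universal cover. Since $R\ge0$, the curvature is bounded by Lemma \ref{Lm:bound}.

Choose cut-off functions $\eta_j\nearrow1$, eventually equal to $1$ on each compact set, with $\sup|\nabla\eta_j|\to0$. Then \eqref{eq:Caccioppoli} shows that $\omega$ is constant. Hence $R-2|{\Ric}|^2\ge0$ by Lemma \ref{Lm:equality} (1). Its integral vanishes by \eqref{eq:scalar integral} and \eqref{eq:tail}, so it is zero.

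By Lemma \ref{Lm:equality} (2) and de Rham's theorem, $M=M_+^k\times M_0^{n-k}$. If $k=0$, then $R=0$ and $M$ is gaussian. Otherwise $M_0=\mathbb{R}^{n-k}$, and $M_+$ is closed by Myers' theorem. Then $M_+=\mathbb{S}^k$, trivially if $k=2$ and by Lemma \ref{Lm:Einstein} if $k\ge3$.
\end{proof}

Corollary \ref{Cor:sec} follows from \eqref{eq:K and sec}, since $K_{\max}=\frac1{2(k-1)}$ on $\mathbb{S}^k\times\mathbb{R}^{n-k}$.

\section{The proof of Theorem \ref{Thm:local}}\label{sec:local}

Throughout this section, $(M_i^n,g_i,f_i,p_i)$ is a sequence of Ricci shrinkers with
\begin{align}\label{eq:sequence}
    \K\le\tfrac12+\varepsilon_i\quad\text{ on }\quad B(p_i,\varepsilon_i^{-1}),\qquad\varepsilon_i\searrow0.
\end{align}
The sequence may collapse, so we first determine its local geometry. We say that something converges \emph{on balls} if it converges uniformly on $B(p_i,r)$ for every fixed $r$.

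By Lemma \ref{Lm:bound}, $|{\Rm}|\le C(n)$ on $B(p_i,\varepsilon_i^{-1})$. The flow of $-\nabla f_i$ preserves the sublevel sets of $f_i$. So Shi's local estimates, applied to the self-similar Ricci flow, give $|\nabla^j\Rm|\le C(n,j,r)$ on $B(p_i,r)$ for large $i$. The derivatives of $f_i$ are then bounded by \eqref{eq:shrinker} and \eqref{eq:potential}.

Given points $x_i$ at bounded distance from $p_i$, pull back $(g_i,f_i)$ by $\exp_{x_i}$ to a Euclidean ball whose radius depends only on $n$. A subsequence converges smoothly to a solution $(U,g,f)$ of \eqref{eq:shrinker} with $\K\le\frac12$. We call any such solution a \emph{local limit}.

\begin{Proposition}\label{Prop:local limits}
After passing to a subsequence, there is a $k\in\{0,2,3,\dots,n\}$ with the following property. If $k=0$, every local limit is Ricci-flat. If $k\ge2$, every local limit is locally isometric to $\mathbb{S}^k\times\mathbb{R}^{n-k}$.
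\end{Proposition}

\begin{proof}
Let $m_i$ be the probability measure of $M_i$. By \eqref{eq:tail}, $m_i(B(p_i,7n))\ge\frac12$. The Bishop-Gromov inequality and \eqref{eq:potential} then give $m_i(B(x,s))\ge c(n,r,s)>0$ for $x\in B(p_i,r)$, $s\in(0,1]$, and large $i$. We deduce the following fact.
\begin{itemize}
    \item[$(*)$] If functions $\varphi_i$ are uniformly Lipschitz on $B(p_i,r)$ and $\int_{B(p_i,r)}|\varphi_i|\,dm_i\to0$ for each $r$, then $\varphi_i\to0$ on balls.
\end{itemize}
Fix cut-off functions $\eta_i:M_i\to[0,1]$, supported in $B(p_i,\varepsilon_i^{-1})$ and equal to $1$ on $B(p_i,\frac12\varepsilon_i^{-1})$, with $|\nabla\eta_i|\le3\varepsilon_i$.

\medskip
\noindent\textbf{Step 1. The function $\omega$ is constant on each local limit.}

By \eqref{eq:Caccioppoli} and \eqref{eq:sequence}, $\int|\nabla(\eta_i\omega)|^2dm_i\le C(n)\varepsilon_i$. By \eqref{eq:Poincare} and $(*)$, there are constants $a_i$ such that $\omega-a_i\to0$ on balls.

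\medskip
\noindent\textbf{Step 2. Each local limit splits.}

Let $\varphi_i=R-2|{\Ric}|^2$ on $M_i$. By Step 1 and Lemma \ref{Lm:equality} (1), its negative part $(\varphi_i)_-$ tends to zero on balls. Since $|\varphi_i|\le C(n)$ on the support of $\eta_i$, the tail estimate in \eqref{eq:tail} gives $\int\eta_i(\varphi_i)_-\,dm_i\to0$. On the other hand, \eqref{eq:scalar integral} and \eqref{eq:tail} give $|\int\eta_i\varphi_i\,dm_i|\le C(n)\varepsilon_i$. Thus $\int\eta_i|\varphi_i|\,dm_i\to0$, and $\varphi_i\to0$ on balls by $(*)$.

So Lemma \ref{Lm:equality} (2) applies to every local limit. In particular, the eigenvalues of $\Ric_{g_i}$ approach the set $\{0,\frac12\}$ on balls. Let $\Pi_i$ be the orthogonal projection onto the sum of the eigenspaces with eigenvalue greater than $\frac14$. On each $B(p_i,r)$, for large $i$, it is smooth and has constant rank. Pass to a subsequence along which this rank is a fixed number $k$. Then every local limit is locally of the form $U_+^k\times U_0^{n-k}$, and $\Pi_i$ converges smoothly to the projection onto $TU_+$. This proves the proposition if $k\le2$.

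\medskip
\noindent\textbf{Step 3. The factor $U_+$ is round if $k\ge3$.}

Fix $L>n$. Let $\sigma_i$ be the least curvature of a plane in the image of $\Pi_i$ over the compact set $\{f_i\le L\}$, attained at a point $x_i$. Consider a local limit at $x_i$, along a subsequence for which $\sigma_i\to\sigma$. Write its base point as $(y,z)\in U_+\times U_0$.

Recall that $f$ is a function on $U_0$, with $f(z)\le L$ and $|\nabla f|^2=f-\frac k2$. So there is a $z'$ near $z$ with $f(z')<L$. Every point of $U_+\times\{z'\}$ is a limit of points of $\{f_i\le L\}$. Hence all sectional curvatures of $U_+$ are at least $\sigma$, and this value is attained at $y$. Lemma \ref{Lm:Einstein} gives $\sigma=\frac1{2(k-1)}$.

Thus $\sigma_i\to\frac1{2(k-1)}$ for every $L>n$. In any local limit, the sectional curvatures of $U_+$ are therefore bounded below by their average, and so they are constant.
\end{proof}

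The next lemma shows that, in the cylindrical case, collapsing can only come from the fundamental group.

\begin{Lemma}\label{Lm:noncollapse}
In Proposition \ref{Prop:local limits}, suppose that $2\le k\le n-1$. Suppose also that, for some fixed $L>n$, the sets $\Omega_i=\{f_i\le L\}$ are connected and simply connected. Then
\begin{align*}
    |B(p_i,7n+1)|\ge c(n)>0\quad\text{ for all large } i.
\end{align*}
\end{Lemma}

\begin{proof}
Consider the vector field $X_i=2(\id-\Pi_i)\nabla f_i$. In a local limit it becomes $2\nabla f$. Therefore
\begin{align}\label{eq:X}
    |\nabla\Pi_i|+|\nabla X_i-(\id-\Pi_i)|+|\nabla^2X_i|+\big||X_i|^2-4f_i+2k\big|\to0\quad\text{ on balls}.
\end{align}
Let $i$ be large, and let $N_i$ be the zero set of $X_i$ in $\Omega_i$. By \eqref{eq:X} and \eqref{eq:potential}, $N_i\subset\{f_i<n\}\subset B(p_i,7n)$.

Along the flow of $-X_i$ we have
\begin{align*}
    \frac{d}{ds}f_i=-\frac12|X_i|^2\le0,\qquad\frac d{ds}|X_i|^2=-2\langle\nabla_{X_i}X_i,X_i\rangle\le-|X_i|^2.
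\end{align*}
So the flow preserves $\Omega_i$ and converges uniformly as $s\to\infty$, giving a deformation retraction onto $N_i$. In particular, $N_i$ is nonempty, connected, and simply connected.

By \eqref{eq:X}, the section $X_i$ of the bundle $\ker\Pi_i$ vanishes transversally. Hence $N_i$ is a closed $k$-dimensional submanifold. A unit tangent vector $w$ of $N_i$ satisfies
\begin{align*}
    \nabla_wX_i=0,\qquad\nabla^2X_i(w,w)+\nabla_{\mathrm{II}(w,w)}X_i=0,
\end{align*}
where $\mathrm{II}$ is the second fundamental form. By \eqref{eq:X}, the first equation shows that $TN_i$ approaches the image of $\Pi_i$. The second then shows that $\mathrm{II}\to0$. By the Gauss equation, the sectional curvatures of $N_i$ tend uniformly to $\frac1{2(k-1)}$. Klingenberg's injectivity radius estimate for simply connected, strictly quarter-pinched manifolds now gives $|N_i|\ge c(n)$.

The bounds on the curvature and on $\mathrm{II}$ provide a $\delta=\delta(n)\in(0,1)$ such that the normal exponential map of $N_i$ has Jacobian at least $\frac12$ on vectors of length at most $\delta$. We claim that the normal injectivity radius of $N_i$ is at least $\delta$. If not, since there are no focal points within distance $\delta$, there is a nontrivial unit speed geodesic $\gamma$ of length less than $2\delta$ that meets $N_i$ orthogonally at both ends. By \eqref{eq:X}, $\gamma'$ stays close to $\ker\Pi_i$, so
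\begin{align*}
    \frac d{ds}\langle X_i,\gamma'\rangle=\langle\nabla_{\gamma'}X_i,\gamma'\rangle\ge\frac12.
\end{align*}
This is impossible, because $X_i$ vanishes at both ends. Thus the $\delta$-tube around $N_i$ is embedded, and its volume is at least $c(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:local}]
We first settle the two extreme cases of Proposition \ref{Prop:local limits}. If $k=0$, then $\Ric_{g_i}\to0$ on $B(p_i,1)$, so $M_i$ is gaussian for large $i$ by Theorem \ref{Thm:CZ}. If $k=n$, then $\Ric_{g_i}-\frac12g_i\to0$ on balls, and Myers' argument for geodesics from $p_i$ bounds the diameter of $M_i$. So $\K\to\frac{n-2}{2(n-1)}<\frac12$ uniformly on $M_i$. By Theorem \ref{Thm:sharp}, $M_i$ is a quotient of $\mathbb{S}^n$ for large $i$.

(1) If the statement fails, there are counterexamples with $\K\le c$ on $B(p_i,i)$. They satisfy \eqref{eq:sequence}, and their local limits have $\K\le c<\frac12$. By Lemma \ref{Lm:examples}, $k=0$ or $k=n$. This contradicts the previous paragraph.

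(2) If the statement fails, there are nonstandard shrinkers satisfying \eqref{eq:sequence} whose potentials have no critical value above $\Lambda$. Their universal covers have the same properties, so we may assume that each $M_i$ is simply connected. By the first paragraph, $2\le k\le n-1$.

Fix $L>\max\{\Lambda,n\}$. Since $f_i$ is proper and has no critical value in $[L,\infty)$, the set $\Omega_i=\{f_i\le L\}$ is a deformation retract of $M_i$. So Lemma \ref{Lm:noncollapse} applies. By the volume and curvature bounds, a subsequence converges in the smooth pointed Cheeger-Gromov sense to a complete shrinker $(M_\infty,g_\infty,f_\infty,p_\infty)$, locally isometric to $\mathbb{S}^k\times\mathbb{R}^{n-k}$.

The only critical value of $f_\infty$ is $\frac k2$. Hence $\{f_\infty\le L\}$ is a deformation retract of $M_\infty$. It is diffeomorphic to $\Omega_i$ for large $i$, since $L$ is a regular value and $\Omega_i$ lies in a ball of fixed radius by \eqref{eq:potential}. Thus $M_\infty$ is simply connected, and $M_\infty=\mathbb{S}^k\times\mathbb{R}^{n-k}$. By Theorem \ref{Thm:CM}, $M_i$ is standard for large $i$, a contradiction.

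(3) If $\K\le1$ on $M$, then $R\le C(n)$ by Lemma \ref{Lm:bound}. Since $f=R$ at critical points, we may apply (2) with $\Lambda=C(n)$.
\end{proof}

\section{The proof of Theorem \ref{Thm:flow}}

For parts (1) and (2) we use Lemma \ref{Lm:key} in its parabolic form. In this way we do not need to know that the blow-up limits are shrinkers.

\begin{Theorem}\label{Thm:ancient}
Let $(M^n,g_t)_{t\in(-\infty,0)}$ be a complete ancient Ricci flow with $\K\le c/|t|$, where $0\le c<\frac12$. Then the flow is flat, or it is a shrinking spherical space form.
\end{Theorem}

\begin{proof}
A complete ancient flow has $R\ge0$ by \cite{Che09}. So Lemma \ref{Lm:bound} gives $|{\Rm}|\le C(n)/|t|$. By Lemma \ref{Lm:key}, $|t|^{2c}\omega$ is a subsolution of the heat equation. Both this function and the curvature are bounded on compact time intervals, so the maximum principle applies. For $s<t<0$ it yields
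\begin{align*}
    |t|^{2c}\sup_M\omega(\cdot,t)\le|s|^{2c}\sup_M\omega(\cdot,s)\le C(n)|s|^{2c-1}.
\end{align*}
Letting $s\to-\infty$, we find that every $g_t$ is Einstein.

If the Einstein constant is zero, the flow is static, and the bound $|{\Rm}|\le C(n)/|t|$ shows that it is flat. Otherwise $g_t=(t_0-t)\bar g$ for some $t_0\ge0$, where $\Ric_{\bar g}=\frac12\bar g$. Then $M$ is closed, and $\K_{\bar g}\le c(t_0-t)/|t|$ for all $t<0$. Letting $t\to-\infty$ gives $\K_{\bar g}\le c$. By Lemma \ref{Lm:Einstein}, $\bar g$ has constant curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:flow}]
Since $M$ is closed, the scalar curvature is bounded below uniformly in time. Suppose that $\rho_x(\K)\le c$ for some $c\in[0,\frac12)$. Take $\tau_i\searrow0$ and put $g^i_t=\tau_i^{-1}g_{\tau_it}$.

Let $I\subset(-\infty,0)$ be a compact interval containing $-1$, and let $r>0$. By Lemma \ref{Lm:bound}, for large $i$,
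\begin{align*}
    |{\Rm_{g^i_t}}|\le\frac{C(n)}{|t|}\quad\text{ on }\quad B_{g^i_t}(x,r),\qquad t\in I.
\end{align*}
By the usual distance distortion estimate, these balls all contain $B_{g^i_{-1}}(x,r/C(n,I))$. Perelman's no local collapsing theorem \cite{Per02} and Hamilton's compactness theorem therefore give a subsequential limit of $(M,g_t^i,x)$. It is a complete ancient flow on $(-\infty,0)$ with $\K\le c/|t|$. Theorem \ref{Thm:ancient} leaves two cases.

Suppose that the limit is flat. Here we argue as in \cite{EMT11}. Let $r_0$ be smaller than its injectivity radius at the base point, and let $\epsilon=\epsilon(n)$ be the constant in the pseudolocality theorem \cite[Theorem 10.3]{Per02}. For large $i$, the $r_0$-ball of $g^i_t$ around $x$ at time $t=-(\epsilon r_0)^2$ is arbitrarily close to a Euclidean ball. Pseudolocality gives
\begin{align*}
    |{\Rm_{g^i_t}}|\le(\epsilon r_0)^{-2}\quad\text{ on }\quad B_{g^i_t}(x,\epsilon r_0),\qquad-(\epsilon r_0)^2\le t<0.
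\end{align*}
Fix one such $i$. By distance distortion, these balls contain a fixed neighborhood of $x$. So $x$ is not singular.

Suppose instead that the limit is a spherical space form. Then $(M,g^i_{-1})$ converges smoothly to a metric of constant positive curvature. By the theorems of Hamilton \cite{Ha82} and Huisken \cite{Hu85}, the flow $g_t$ shrinks to a round point at its maximal time. This time is $0$, because $\min_MR_{g_{-\tau_i}}\to\infty$. It follows that $|t|K\to\frac1{2(n-1)}$ uniformly over all planes, and so $\rho_x(\K)=\frac{n-2}{2(n-1)}$.

This dichotomy proves (1) and (2) for $\K$. The statements for $K_{\max}$ follow from \eqref{eq:K and sec}.

Under the hypothesis of (3), the flow is of Type I by Lemma \ref{Lm:bound}. By \cite{Na10,EMT11}, every fixed-point blow-up limit at a singular point is the canonical flow of a nonflat Ricci shrinker. This shrinker, which is the slice $t=-1$ of the limit, satisfies $\K\le\frac12+\varepsilon_0(n)$. It is therefore standard by Theorem \ref{Thm:local} (3).
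\end{proof}

\end{document}
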